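# The topological string/spectral theory correspondence for local $\mathbb P^1\times\mathbb P^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grassi–Hatsuda–Mariño formula for the spectral determinant of the quantized mirror curve of local $\mathbb P^1\times\mathbb P^1$, for every $\hbar>0$ and every positive mass, with an explicit constant. The proof also covers the complex masses that give the ABJ(M) matrix models. Its starting point is a $q$-Painlevé equation, which we derive from the difference equation of a $q$-Gamma weight.

## 1. Introduction

Let $[x,p]=i\hbar$ and $m=e^\ell>0$. The quantized mirror curve of local $\mathbb P^1\times\mathbb P^1$ and its spectral determinant are
$$H=e^x+e^{-x}+m^{1/2}(e^p+e^{-p}),\qquad \Xi(\kappa,\ell)=\det(1+\kappa H^{-1}).$$
Grassi, Hatsuda and Mariño [GHM], building on [HMO, HMMO], conjectured an exact formula for $\Xi$ in terms of enumerative invariants.

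### 1.1 The formula

Write $\operatorname{sh}w=2\sinh(w/2)$ and $\operatorname{ch}w=2\cosh(w/2)$. Let $\lambda=(\lambda^+,\lambda^-)$ be a pair of partitions. Put $a_\pm=\pm a$ and $\epsilon_+=\epsilon_1+\epsilon_2$. The box $(i,j)$ of $\lambda^\alpha$ has content $c=a_\alpha+(i-1)\epsilon_1+(j-1)\epsilon_2$. The multiset $T_\lambda$ of $4|\lambda|$ tangent weights is defined by
$$\sum_{w\in T_\lambda}f(w)=\sum_{\alpha,c}\big[f(a_\alpha-c)+f(c-a_\alpha+\epsilon_+)\big]-\sum_{c,c'}\big[f(u)-f(u+\epsilon_1)-f(u+\epsilon_2)+f(u+\epsilon_+)\big]_{u=c-c'}.\tag{1}$$
Nekrasov's partition function is
$$Z(a,m;\epsilon_1,\epsilon_2)=\sum_\lambda\omega_\lambda,\qquad \omega_\lambda=m^{|\lambda|}\prod_{w\in T_\lambda}(\operatorname{sh}w)^{-1}.$$

Put $t=(t_1,t_2)=(2a-\ell,2a)$ and $Q_i=e^{-t_i}$. Define power series in $Q_1,Q_2$ by
$$\mathcal F=\log Z-\sum_{k\ge1}\frac{\operatorname{ch}(k\epsilon_+)\,Q_2^k}{k\operatorname{sh}(k\epsilon_1)\operatorname{sh}(k\epsilon_2)},\qquad F(t;\epsilon)=\mathcal F|_{\epsilon_1=-\epsilon_2=\epsilon},\qquad W(t;\epsilon)=\lim_{\epsilon_2\to0}\epsilon_2\mathcal F|_{\epsilon_1=\epsilon}.$$
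These are the Gopakumar–Vafa and Nekrasov–Shatashvili free energies. Let $W^{\rm inst}$ be the part of $W$ that comes from $\log Z$.

With the Euler operator $E=a\partial_a+\ell\partial_\ell+\epsilon\partial_\epsilon$, the grand potential is
$$J(a,\ell)=P(a,\ell)+\frac{i}{2\pi}\big((E-1)W\big)(t;i\hbar)+F\Big(\frac{2\pi t}{\hbar};\frac{4\pi^2i}{\hbar}\Big),\tag{2}$$
$$P(a,\ell)=\frac{2a^3}{3\pi\hbar}-\frac{a^2\ell}{2\pi\hbar}+\Big(\frac{\pi}{3\hbar}-\frac{\hbar}{12\pi}\Big)a .$$
The quantum mirror map [ACDKV] is
$$a(\mu,\ell)=\mu+\operatorname{CT}\log(1+e^{-\mu}H),\tag{3}$$
where CT is the constant term in $e^x,e^p$. It converges for $|e^\mu|>2+2|m|^{1/2}$.

Finally, put
$$G(s)=\frac{\coth(\hbar s/2)}{4s\sinh^2\pi s},\qquad \Phi(a)=\mathrm{f.p.}\!\int_{\mathbb R}e^{2ias}G(s)\,ds\quad(|\operatorname{Im}a|<\pi),$$
$$A(\ell)=-\Phi\Big(\frac{i\pi}2\Big)-\frac{\pi\ell}{8\hbar}+\int_{\mathbb R-i0}\frac{e^{is\ell}\,ds}{8s\sinh(\hbar s)\sinh^2\pi s}.$$
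Here f.p. is the mean of the integrals passing above and below $0$.

**Theorem 1.** There are locally bounded functions $L(\hbar)$ and $\mu_0(\hbar)$ on $(0,\infty)$ with the following properties.

1. If $\hbar/\pi$ is an irrational algebraic number, the series (2) converges absolutely for $\operatorname{Re}t_1,\operatorname{Re}t_2>L$. Its sum extends continuously to all $\hbar>0$, and the extension is holomorphic in $t$.
2. For all $\hbar>0$, $|\operatorname{Im}\ell|<2\pi+\hbar$ and $\operatorname{Re}\mu>\mu_0+\max(0,\operatorname{Re}\ell/2)$,
$$\boxed{\ \Xi(e^\mu,\ell)=e^{A(\ell)}\sum_{n\in\mathbb Z}\exp J\big(a(\mu,\ell)+2\pi in,\ \ell\big).\ }\tag{4}$$
The sum converges absolutely and locally uniformly.

For complex $\ell$, $\Xi$ is the analytic continuation described in §2. At rational $\hbar/\pi$, individual terms of (2) have poles, and the extension in part 1 is the pole cancellation of [HMO]. Formula (4) determines the whole entire function $\Xi$, and hence the spectrum: the coefficient of $\kappa^N$ is $\frac1{2\pi i}\int e^{A+J-N\mu}d\mu$ along a vertical line.

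### 1.2 Previous results and what is new

The trace-class property and the Weyl law are proved in [KM, LST], and the kernel of $H^{-1}$ is computed in [KMZ]. Bonelli, Grassi and Tanzini proved the conjecture in a four-dimensional scaling limit with $\hbar\to\infty$ [BGT1]. In [BGT2] they showed that the right side of (4) solves a $q$-Painlevé equation, using a formula later proved in [BS, MN]. They asked for a direct proof that the left side does.

Consequences of the conjecture at $\hbar=2\pi$ are proved in [DKS]. Recent work treats quantization conditions in a four-dimensional limit [BGR] and formal identities for the mirror map [Hu].

To my knowledge, (4) has not been proved before at any finite $\hbar$. Theorem 1 proves it for all $\hbar>0$, including convergence and the constant. Theorem 2 answers the question of [BGT2]. We do not treat other geometries, such as local $\mathbb P^2$.

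The first idea comes from Biane [Bi]. A quotient of $q$-Gamma functions satisfies a first-order difference equation with a rational coefficient, and this forces a $q$-Painlevé equation on the objects built from that weight. Biane applies this to orthogonal polynomials on the circle. We apply it to the kernel of $H^{-1}$, whose weight is such a quotient with $|q|=1$.

The Painlevé equation determines $\Xi$ up to four periodic functions of $\ell$ (§6). A Szegő-type formula at small $\hbar$ identifies these functions (§5), and analytic continuation in $\hbar$ completes the proof (§7).

### 1.3 Results quoted

**(Q1)** [KMZ, §2.1]. Let $\mathsf b^2=\hbar/\pi$, and let $\Phi_{\mathsf b}$ be Faddeev's quantum dilogarithm. Put
$$\gamma(z)=\frac{\Phi_{\mathsf b}(z/2\pi\mathsf b+i\mathsf b/4)}{\Phi_{\mathsf b}(z/2\pi\mathsf b-i\mathsf b/4)}=\exp\int_{\mathbb R-i0}\frac{e^{isz}\,ds}{4s\sinh(\pi s)\cosh(\hbar s/2)}.$$
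Then $H^{-1}$ is unitarily equivalent to the operator with kernel
$$\frac{V_r(z)^{1/2}\,V_r(z')^{1/2}}{4\hbar\cosh\big(\pi(z-z')/2\hbar\big)},\qquad V_r(z)=\gamma(r+z)\gamma(r-z),\qquad r=\ell/2.\tag{5}$$

**(Q2)** $F$ is the Gromov–Witten potential of local $\mathbb P^1\times\mathbb P^1$ [EK, Zh, LLLZ]. In particular it is symmetric in $t_1,t_2$. By [Pe, Ko],
$$F=\sum_{d\neq0}\sum_{g\ge0}\sum_{k\ge1}\frac{n_d^g}{k}\big(-\operatorname{sh}(k\epsilon)^2\big)^{g-1}Q^{kd},$$
with finitely many nonzero $n^g_d$ for each $d\in\mathbb Z_{\geq0}^2$.

**(Q3)** [BS, Theorem 2.2], also [MN]. Write $Z(a,m)=Z(a,m;\epsilon,-\epsilon)$ and $c_n=\prod_{|i|<|n|}\operatorname{sh}(2a+i\epsilon)^{-2(|n|-|i|)}$, where $i$ runs over integers. For $j=0,1$, with congruences modulo 2,
$$\sum_{n\equiv j}m^{\frac{n^2}2}c_ne^{2na}Z(a+\tfrac{n\epsilon}2,e^{\epsilon}m)Z(a-\tfrac{n\epsilon}2,e^{-\epsilon}m)=\sum_{n\in\mathbb Z}m^{\frac{n^2+[n\not\equiv j]}2}c_nZ(a+\tfrac{n\epsilon}2,m)Z(a-\tfrac{n\epsilon}2,m).$$
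These are the coefficients of $s^0$ in the bilinear equations of [BS], with $z^{1/2}=-m^{1/2}$.

**(Q4)** The vanishing blowup equation [NY, Theorem 2.5, rank 2, $k=d=1$]:
$$\sum_{n\ \rm odd}\frac{m^{n^2/4}}{l_n(a)}\,Z(a+\tfrac{n\epsilon_1}2,m;\epsilon_1,\epsilon_2-\epsilon_1)\,Z(a+\tfrac{n\epsilon_2}2,m;\epsilon_1-\epsilon_2,\epsilon_2)=0 .$$
Here $l_{-n}(a)=l_n(-a)$, and for $n>0$
$$l_n(a)=\prod_{i,j\ge0,\ i+j<n}\operatorname{sh}(-2a-i\epsilon_1-j\epsilon_2)\prod_{i,j\ge1,\ i+j\le n}\operatorname{sh}(2a+i\epsilon_1+j\epsilon_2).$$

## 2. From the weight to $q$-Painlevé

In this section $\hbar$ may be complex, with $\operatorname{Re}\hbar>0$. The integral in (Q1) shows that $\gamma$ is holomorphic and nonzero for $|\operatorname{Im}z|<\pi+\operatorname{Re}\hbar/2$. On closed substrips, $|\gamma(z)|\le C\min(1,e^{-\operatorname{Re}z/2})$. Taking residues gives
$$\gamma(-z)=e^{z/2}\gamma(z),\qquad \gamma(z+\tfrac{i\hbar}2)\gamma(z-\tfrac{i\hbar}2)=\frac1{1+e^z},\qquad \frac{\gamma(z+i\pi)}{\gamma(z-i\pi)}=\frac{1-ie^{\pi z/\hbar}}{1+ie^{\pi z/\hbar}}.\tag{6}$$
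The last identity is the analogue of Biane's difference equation for the weight.

The operator (5) is the Fourier multiplier $(2\cosh\hbar s)^{-1}$ placed between two factors $V_r^{1/2}$. For $\operatorname{Re}\ell\le0$ its norm is $O(1)$. Writing it as a product of two Hilbert–Schmidt operators shows that its trace norm is $O(\|V_r\|_1)=O(1+|\ell|)$.

Thus $\Xi$ is holomorphic in $(\kappa,\ell,\hbar)$ for $|\operatorname{Im}\ell|<2\pi+\operatorname{Re}\hbar$. For $\operatorname{Re}\ell\le0$, locally uniformly in $\hbar$ and $\operatorname{Im}\ell$,
$$|\Xi|\le e^{C|\kappa|(1+|\ell|)},\qquad\text{and}\qquad \log\Xi=O(1+|\ell|)\ \text{ for small }|\kappa|.\tag{7}$$

**Theorem 2.** Put $\theta=e^{\pi\ell/2\hbar}$ and $X_j(\ell)=\Xi((-1)^j\kappa,\ell)$ for $j=0,1$. For $|\operatorname{Im}\ell|<\operatorname{Re}\hbar$,
$$(1+\theta^2)\,X_j(\ell+2\pi i)\,X_j(\ell-2\pi i)=X_j(\ell)^2+\theta^2X_{1-j}(\ell)^2.\tag{8}$$

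*Proof.* Put $\zeta=e^{\pi z/\hbar}$. The Fredholm series gives $\Xi=\mathcal D[\kappa V_r]$, where
$$\mathcal D[w]=\sum_{N\ge0}\frac1{N!}\int\det\Big(\frac1{\zeta_i+\zeta_j}\Big)\prod_{i=1}^N\frac{w(z_i)\zeta_i\,dz_i}{2\hbar}.$$
Let $f_b=(\zeta-b)/(\zeta+b)$. We use Fay's identity in the form
$$\mathcal D[w]\,\mathcal D[wf_{x_1}f_{x_2}f_{y_1}f_{y_2}]\,\det\Big(\frac1{x_i+y_j}\Big)_{i,j=1}^2=\det\Big(\frac{\mathcal D[wf_{x_i}f_{y_j}]}{x_i+y_j}\Big)_{i,j=1}^2 .$$
For a measure with finitely many atoms $w_i$, this is the Desnanot–Jacobi identity for the matrix $\big(\delta_{ij}+w_i/(\zeta_i+\zeta_j)\big)$ bordered by two Cauchy rows and two Cauchy columns. The minors are evaluated by Cauchy's formula. The coefficient of $w_1\cdots w_N$ is an identity between symmetrized integrands, which gives the general case.

Take $x_1=i\theta$, $x_2=1/(i\theta)$, $y_1=0$ and $y_2\to\infty$. With $\phi_\pm=(1-i\theta\zeta^{\pm1})/(1+i\theta\zeta^{\pm1})$, we obtain
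$$(1+\theta^2)\,\mathcal D[w]\,\mathcal D[w\phi_+\phi_-]=\mathcal D[w\phi_+]\,\mathcal D[w\phi_-]+\theta^2\,\mathcal D[-w\phi_+]\,\mathcal D[-w\phi_-].$$
Now let $w=\kappa V_{r-i\pi}$. By (6), $w\phi_+\phi_-=\kappa V_{r+i\pi}$ and $w\phi_\pm=\kappa V_r(\cdot\pm i\pi)$. The function $\sigma\mapsto\mathcal D[\kappa V_r(\cdot+\sigma)]$ is holomorphic in a strip containing $\pm i\pi$. It is constant for real $\sigma$, by translation invariance, so it is constant. This gives (8). ∎

## 3. The Nekrasov–Shatashvili limit

All statements in this section are coefficientwise in $m$. Assume $\epsilon_1=\epsilon\notin2\pi i\mathbb Q$ and $2a\notin\epsilon\mathbb Z+2\pi i\mathbb Z$. Modulo $m^N$, only multiples $j\epsilon$ with $|j|\le N$ matter in these conditions.

Put $\langle f\rangle=Z^{-1}\sum\omega_\lambda f(\lambda)$. Index rows by $r=(\alpha,i)$ and write $\lambda_r=\lambda^\alpha_i$. The next lemma is a formal-series version of the limit-shape argument of [NPS].

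**Lemma 3.** The series $\epsilon_2\log Z$ is regular at $\epsilon_2=0$. There are $y_r\in m^i\mathbb C[[m]]$ such that, for every formal power series $f$,
$$\big\langle f((\epsilon_2\lambda_r)_r;\epsilon_2)\big\rangle\big|_{\epsilon_2=0}=f((y_r)_r;0).$$

*Proof.* Modulo a power of $m$, only finitely many rows occur. Put $n_r=\lambda_i^\alpha-\lambda^\alpha_{i+1}$. By the arm–leg form of (1), the weights that vanish at $\epsilon_2=0$ are $j\epsilon_2$ with $1\le j\le n_r$.

Apply (1) to the function equal to $\log(\operatorname{sh}w/w)$ near $0$ and to $\log\operatorname{sh}w$ near the other points of $\epsilon\mathbb Z+\{0,\pm2a\}$. By Faulhaber's formula, summing over a row gives $\epsilon_2^{-1}$ times a power series in $\epsilon_2\lambda_r$ and $\epsilon_2$. The summand of the double sum in (1) is divisible by $\epsilon_2$. Hence
$$\omega_\lambda=e^{\mathcal U(\epsilon_2n;\epsilon_2)/\epsilon_2}\prod_r\frac{z_r^{n_r}}{n_r!\,\epsilon_2^{n_r}},\qquad z_r=m^i,$$
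where $\mathcal U$ is a power series with $\mathcal U(0;\epsilon_2)=0$.

Treat the $z_r$ as independent variables, replace $\mathcal U$ by $s\,\mathcal U$, and write the resulting sum as $e^{\mathcal G/\epsilon_2}$. Then $\mathcal G|_{s=0}=\sum z_r$, and
$$\partial_s\mathcal G=\mathcal U(z\partial_z\mathcal G+\epsilon_2z\partial_z;\epsilon_2)\cdot1 .$$
The coefficient of $z^n$ in $\mathcal G$ therefore solves a linear ODE in $s$. Its coefficient $\mathcal U(\epsilon_2n;\epsilon_2)/\epsilon_2$ is regular, and its source involves only lower coefficients of $\mathcal G$. By induction, $\mathcal G$ is regular at $\epsilon_2=0$.

Finally, $\langle f(\epsilon_2n;\epsilon_2)\rangle=f(z\partial_z\mathcal G+\epsilon_2z\partial_z;\epsilon_2)\cdot1$, which equals $f(z\partial_z\mathcal G;0)$ at $\epsilon_2=0$. ∎

Thus, inside expectations, $\epsilon_2\sum_c$ becomes the functional
$$\nu(f)=\sum_r\int_{c_r}^{c_r+y_r}f(c)\,dc,\qquad c_r=a_\alpha+(i-1)\epsilon,$$
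expanded in powers of $m$. Put
$$h(x)=\tfrac12\tanh\tfrac x2,\qquad g(x)=\tfrac x2\coth\tfrac x2,\qquad k(x)=-\nu_c\,h(x-c).$$

**Lemma 4.** There is a series $\kappa(a,m)=2\cosh a+O(m)$ such that $Y(x)=(2\cosh x+2\cosh a)\,e^{k(x)-k(x-\epsilon)}$ satisfies
$$Y(x)+\frac m{Y(x-\epsilon)}=2\cosh x+\kappa.\tag{9}$$
Moreover,
$$(E-1)W^{\rm inst}=\ell\,\nu(1)-\sum_\alpha\nu_c\big[g(c-a_\alpha)+g(c-a_\alpha+\epsilon)\big]+\nu_c\nu_{c'}\,g'(c-c'+\epsilon).\tag{10}$$

*Proof.* For (9) we use Nekrasov's $qq$-character argument [Ne]. Let
$$\Sigma_\lambda=e^a+e^{-a}-(1-e^{\epsilon_1})(1-e^{\epsilon_2})\sum_ce^c=\sum_{c\ \rm addable}e^c-\sum_{c\ \rm removable}e^{c+\epsilon_+}.$$
Let $\mathsf Y_\lambda(x)=\prod\operatorname{sh}(x-s)$, taken over the exponents $s$ of $\Sigma_\lambda$ with their signed multiplicities. By (1), adding a box $c$ changes $\sum_{T_\lambda}e^w$ by $e^{-c}\Sigma_\lambda+e^{c+\epsilon_+}\Sigma^*_{\lambda+c}$, where $*$ negates exponents. Therefore
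$$\omega_{\lambda+c}\operatorname*{Res}_{x=c}\mathsf Y_{\lambda+c}(x+\epsilon_+)=-m\,\omega_\lambda/\mathsf Y_\lambda'(c).$$
So $\langle\mathsf Y(x)+m/\mathsf Y(x-\epsilon_+)\rangle$ has no poles. By its behaviour at $x=\pm\infty$, it is $2\cosh x$ plus a constant. Apply Lemma 3 to $-\mathsf Y(x+i\pi)$ to get (9).

For (10), the Euler operator in $(a,\ell,\epsilon_1,\epsilon_2)$ sends $\log\omega_\lambda$ to $\ell|\lambda|-\sum_{T_\lambda}g(w)$. Take expectations and multiply by $\epsilon_2$. The left side tends to $(E-1)W^{\rm inst}$. Since $g$ is holomorphic at $0$, formula (1) and Lemma 3 apply to the right side. The term $\nu_c\nu_{c'}g'(c-c')$ vanishes because $g'$ is odd. ∎

The definitions show that $\kappa(a,m)$ and $W^{\rm inst}$ are even in $a$. Under $a\mapsto a+\pi i$, the first changes sign and the second is unchanged. For $\kappa=2\cosh a_0$ with $0<\operatorname{Im}a_0<\pi$, let $a(\kappa,m)=a_0+O(m)$ be the inverse series. Then $a(-\kappa,m)=\pi i-a(\kappa,m)$.

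Take $\epsilon=i\hbar$, and put $Sf(x)=f(x+\epsilon)$ and $R=m^{1/2}$. Equation (9) is equivalent to
$$H+\kappa=(1+RS^{-1}Y^{-1})\,Y\,(1+RY^{-1}S).\tag{11}$$

For real $\hbar$ and large $\kappa$, this identifies $a(\kappa,m)$ with the mirror map (3), by a known argument (see [Hu, §3.2]). Since CT is a trace, $\operatorname{CT}\log$ is additive on products of series in $1/\kappa$. The outer factors of (11) contribute $0$. Also $\operatorname{CT}\log Y$ is the mean of $\log Y$ over $x\in i[0,2\pi]$. This mean equals $a$, because $k(x)-k(x-\epsilon)$ has mean zero.

## 4. Convergence of the grand potential

Write $|d|=d_1+d_2$. Call a series $\sum f_dQ^d$ *tame* if each $f_d$ is a Laurent polynomial in $e^\epsilon$ of degree $O(|d|^2)$ whose coefficients have absolute sum at most $C^{|d|}$.

Given the degree bound, it suffices to bound $f_d$ exponentially for imaginary $\epsilon$. Exact division of $f_d$ by $\operatorname{sh}(|d|\epsilon)^2$ preserves tameness. Both steps cost only a factor polynomial in $|d|$.

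**Lemma 5.** With $n_d=n_d^0$, we have $|n_d|\le C^{|d|}$ and
$$F=-\sum_{d,k}\frac{n_dQ^{kd}}{k\operatorname{sh}(k\epsilon)^2}+\tilde F,\qquad W=\sum_{d,k}\frac{n_d\coth(k\epsilon/2)}{2k^2}Q^{kd}+\tilde W,\tag{12}$$
where $\tilde F$ and $\tilde W$ are tame. Also, $W$ is symmetric in $t_1,t_2$.

*Proof.* By their definition, the coefficients $F_d$ and $W_d$ are rational in $e^\epsilon$. Their poles lie at roots of unity and at $0,\infty$, and the latter have order $O(|d|^2)$.

Let $\epsilon$ be imaginary and not in $2\pi i\mathbb Q$. Use the submultiplicative seminorms $\|f\|_N=\sum_{|d|\le N}|f_d|\rho^{|d|}$. They are invariant under translation of $t$ by $\epsilon\mathbb Z^2$.

*The bound for $F$.* For $v\in\mathbb Z^2$, put $\delta_vF=F(t+\epsilon v)+F(t-\epsilon v)-2F(t)$. Its coefficients are $F_d\operatorname{sh}(\epsilon\,v\cdot d)^2$. Let $M_N=\|\delta_{(1,0)}F\|_N$. The symmetry in (Q2) gives
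$$\|\delta_vF\|_N\le2(v_1^2+v_2^2)M_N .$$
Since $c_n=Q_2^{n^2}\exp\delta_{(0,n)}(F-\log Z)$, the case $j=0$ of (Q3) reads
$$\sum_{n\ \rm even}Q_1^{n^2/2}Q_2^{n^2/2-n}e^{\delta_{(n-1,n)}F}=\sum_{n\in\mathbb Z}Q_1^{\lceil n^2/2\rceil}Q_2^{\lfloor n^2/2\rfloor}e^{\delta_{(n,n)}F}.$$
Isolating the terms $n=0$ gives
$$\|e^{\delta_{(1,0)}F}-1\|_N\le2\sum_{n\ne0}\rho^{n^2/2}e^{7n^2M_{N-1}}.$$
For a small absolute constant $\rho$, the right side is at most $1/2$ whenever $M_{N-1}\le1$. By induction, $M_N\le1$ for all $N$.

Hence $\delta_{(1,1)}F$ is tame. Its value at $\epsilon=0$ bounds $\sum_{k\mid d}n_{d/k}k^{-3}$ exponentially, and Möbius inversion then bounds $n_d$. By (Q2), $\tilde F_d$ is a Laurent polynomial. Dividing by $\operatorname{sh}(|d|\epsilon)^2$ shows that $\tilde F$ is tame.

*The bound for $W$.* Put $\mathbf 1=(1,1)$ and $\partial=\partial_{t_1}+\partial_{t_2}$. Divide (Q4) by $Z(a,m;\epsilon_1-\epsilon_2,\epsilon_2)$ and let $\epsilon_2\to0$. The factors $l_n$ supply the terms $F-\log Z$ and $W-W^{\rm inst}$, and we obtain
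$$\sum_{n\ \rm odd}(-1)^{n(n+1)/2}(Q_1Q_2)^{n^2/4}e^{-\epsilon(n^3-n)/6}\exp\big(F(t+n\epsilon\mathbf 1)+n\,\partial W\big)=0 .$$
Set $U=F(t+\epsilon\mathbf 1)-F(t-\epsilon\mathbf 1)+2\partial W$. Then
$$\operatorname{sh}U=\sum_{n\ {\rm odd},\ |n|\ge3}\pm(Q_1Q_2)^{(n^2-1)/4}e^{-\epsilon(n^3-n)/6}e^{nU/2+R_n}.$$
Here $R_n$ is $F(t+n\epsilon\mathbf 1)$ minus its affine interpolation in $n$ at $n=\pm1$. It is a combination of translates of $\delta_{(1,1)}F$ of total weight at most $n^2$, so $\|R_n\|_N\le4n^2$.

The same induction, with a smaller $\rho$, gives $\|U\|_N\le1$. So $U$ is tame. The recursion is symmetric in $t_1,t_2$, so $U$ and $W$ are symmetric.

Now $U_d=-F_d\operatorname{sh}(2|d|\epsilon)-2|d|W_d$. The explicit sums in (12) contribute to $U$ the series
$$\sum_{d,k}\frac{n_d}k\Big[\frac{\operatorname{sh}(2|d|k\epsilon)}{\operatorname{sh}(k\epsilon)^2}-|d|\coth\frac{k\epsilon}2\Big]Q^{kd}.$$
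The poles in each bracket cancel, so this series is tame. Hence $\tilde W$ is tame. ∎

**Proof of Theorem 1, part 1.** Let $\varphi(u)=\int_{\mathbb R+i0}e^{ius}G(s)\,ds$. The residue at $0$ gives
$$\Phi(a)=P(a,0)+\varphi(2a).\tag{13}$$
Put $u_0=\frac12\min(1,2\pi/\hbar)$. For $\operatorname{Re}u\ge1$, move the contour to the half-lines $\operatorname{Re}s=\pm(1+|u|)^{-1}$, $\operatorname{Im}s\ge u_0$, joined at the bottom. This continues $\varphi$ analytically, and the result is continuous in $\hbar$.

On this contour, both $\coth(\hbar s/2)$ and the integral of $|\sinh\pi s|^{-2}$ over a unit length are $O(1+|u|)$. Hence $|\varphi(u)|\le C(1+|u|)^2e^{-u_0\operatorname{Re}u}$.

If $\hbar/\pi$ is irrational algebraic, Liouville's inequality bounds all small divisors polynomially. So (2) converges absolutely for large $\operatorname{Re}t_i$. Summing the residues at $s=ik$ and $s=2\pi ik/\hbar$ shows that $\varphi(d\cdot t)$ is the contribution to (2) of the explicit sums in (12) for one class $d$ with $n_d=-2$. Thus
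$$J=P-\tfrac12\sum_dn_d\,\varphi(d\cdot t)+\frac i{2\pi}\big((E-1)\tilde W\big)(t;i\hbar)+\tilde F\Big(\frac{2\pi t}\hbar;\frac{4\pi^2i}\hbar\Big).$$
By Lemma 5, this expression converges locally uniformly for all $\hbar>0$ and $\operatorname{Re}t_i>L$. It satisfies
$$|J-P|\le C(1+|t|)^2e^{-u_0\min_i\operatorname{Re}t_i}.\tag{14}$$
This proves part 1. ∎

We also have
$$\operatorname{Re}\big[P(a+2\pi in,\ell)-P(a,\ell)\big]=-\frac{2\pi n^2}\hbar\operatorname{Re}(t_1+t_2)+O(|n|).$$
After enlarging $L$, this Gaussian decay dominates (14). So the sum in (4), which we call $\Theta(\mu,\ell)$, converges locally uniformly. It is holomorphic in $(\mu,\ell)$ and continuous in $\hbar$.

For fixed $\ell$, $\Theta$ is not identically zero, because the term $n=0$ dominates as $t_1+t_2\to+\infty$ through real values.

## 5. A Szegő formula at small $\hbar$

With $\epsilon=i\hbar$ and $a=a(\kappa,m)$, define
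$$\mathcal S(\kappa)=\Phi(a)-\frac{a^2\ell}{2\pi\hbar}+\frac i{2\pi}(E-1)W^{\rm inst}.$$
This is a formal series in $m$ whose coefficients are affine in $\ell$. Let $[\,\cdot\,]_N$ denote truncation modulo $m^N$.

**Proposition 6.** Let $N\ge2$ and $\hbar_N=\pi/(8N+12)$. As $\ell\to-\infty$ through real values,
$$\log\Xi(\kappa,\ell)=[\mathcal S(\kappa)-\mathcal S(0)]_N+O(|\ell|m^N),$$
uniformly for $|\kappa|\le1$ and $\hbar$ in compact subsets of $(0,\hbar_N)$.

*Proof.* **Step 1: an approximate resolvent.** Solve (9) formally in $m$ at fixed $\kappa$, and let $\mathsf L=[\log Y]_N$. In Steps 1 and 2, $Y$ denotes $e^{\mathsf L}$.

The function $2\cosh x+\kappa$ has no zeros for $|\operatorname{Im}x|\le\pi/4$. So $\mathsf L$ is holomorphic for $|\operatorname{Im}x|\le(N+3)\hbar$, and there
$$\mathsf L=\log(2\cosh x+\kappa)+O(e^{-2|\operatorname{Re}x|}).$$
The defect $\eta=2\cosh x+\kappa-Y(x)-m/Y(x-\epsilon)$ is $O(m^N)$, uniformly on $\mathbb R$.

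Let $\chi$ be the convolution of $\mathsf L$ with $\pi/(2\hbar\cosh^2(\pi x/\hbar))$. This kernel has Fourier transform $(\hbar s/2)/\sinh(\hbar s/2)$. Put
$$\Psi(x)=\exp\Big(\frac1\epsilon\int_0^{x-\epsilon/2}\chi\Big),\qquad B(x)=\frac1{\Psi(x)\Psi(x+\epsilon)}.$$
Then $\Psi(x+\epsilon)=Y(x)\Psi(x)$ and $|\Psi(x+iy)|\asymp e^{|x|(y/\hbar-1/2)}$. In particular, $B$ is bounded on $\mathbb R$. Also
$$-\epsilon B'/B=2\,\mathcal C\mathsf L,$$
where $\mathcal C$ is the symmetric Fourier multiplier $\frac{\hbar s}2\coth\frac{\hbar s}2$.

We have $Y^{-1}S=\Psi S\Psi^{-1}$ and $S^{-1}Y^{-1}=\Psi^{-1}S^{-1}\Psi$. In view of (11), consider the uniformly bounded operator
$$\Gamma=\Psi\,(1+RS)^{-1}B\,(1+RS^{-1})^{-1}\Psi .$$
Let $f$ be a Gaussian times a polynomial. The symbols $(1+Re^{\pm\hbar s})^{-1}$ are holomorphic for $|\operatorname{Im}s|<\pi/\hbar$, and $\pi/\hbar>28$. By the Paley–Wiener theorem, $\Gamma f$ is holomorphic for $|\operatorname{Im}x|<2\hbar$ and decays faster than $e^{-2|x|}$ on closed substrips.

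So $\Gamma f$ lies in the domain of each term of $H$, and the factorization gives $(H+\kappa-\eta)\Gamma f=f$. Hence $\Gamma=(H+\kappa)^{-1}(1+\eta\Gamma)$. Since $H\ge2$ and $\|H^{-1}\|_1=O(|\ell|)$, the operator $\Gamma$ is trace class and
$$\partial_\kappa\log\Xi=\operatorname{Tr}\Gamma+O(|\ell|m^N).$$

**Step 2: its trace.** The operator $M=(1+RS^{-1})^{-1}\Psi^2(1+RS)^{-1}$ has a Schwartz kernel in Fourier space. The operators $\Gamma$ and $MB$ are both trace class and have the same nonzero eigenvalues. So $\operatorname{Tr}\Gamma=\int M(x,x)B(x)\,dx$. The formula
$$\int_{\mathbb R}\frac{dp}{(1+ue^p)(1+ve^{-p})}=\frac{-\log uv}{1-uv}$$
gives
$$M(x,x)=\frac1{2\pi\hbar}\,\frac{-\ell+\epsilon\partial_x}{1-mS^{-1}}\,\Psi(x)^2 .$$

Expand the denominator to order $N$. The remainder is $m^N$ times the same multiplier applied to the Schwartz function $\Psi(x-N\epsilon)^2$. The symbol is $u/(1-e^{-u})$ at $u=-\ell-\hbar s$, which grows at most linearly and has bounded derivative. So the remainder has $L^1$ norm $O(|\ell|m^N)$.

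Next,
$$B(x)\Psi(x-n\epsilon)^2=Y(x)^{-1}\prod_{j=1}^nY(x-j\epsilon)^{-2}.$$
Differentiating (9) in $\kappa$ and iterating shows that the sum of these terms over $n<N$, with weights $m^n$, is $\partial_\kappa\mathsf L+O(m^Ne^{-|x|})$. Integration by parts now gives
$$\partial_\kappa\log\Xi=\frac1{2\pi\hbar}\int_{\mathbb R}(-\ell+2\,\mathcal C\mathsf L)\,\partial_\kappa\mathsf L\,dx+O(|\ell|m^N).\tag{15}$$

**Step 3: evaluation.** We work modulo $m^N$. By Lemma 4, $\mathsf L=\mathsf L_0+\mathsf L_1$, where
$$\mathsf L_0=\log(2\cosh x+2\cosh a),\qquad \mathsf L_1=k(x)-k(x-\epsilon).$$
Since $\operatorname{Im}a_0\in[\pi/3,2\pi/3]$, all points $c$ and $c+\epsilon$ that occur satisfy $|\operatorname{Im}|<\pi$.

The Fourier transform of $\mathsf L_0$ is the finite part of $-2\pi\cos(as)/(s\sinh\pi s)$. That of $\partial_a\mathsf L_0$ is $2\pi\sin(as)/\sinh\pi s$. By Parseval's formula, the terms of (15) involving only $\mathsf L_0$ equal $\partial_\kappa\big(\Phi(a)-a^2\ell/2\pi\hbar\big)$.

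The remaining terms equal $\partial_\kappa I/2\pi\hbar$, where
$$I=\int\big(-\ell\,\mathsf L_1+2\,\mathsf L_0\,\mathcal C\mathsf L_1+\mathsf L_1\,\mathcal C\mathsf L_1\big)\,dx .$$
We have $\int\mathsf L_1=-\epsilon\,\nu(1)$ and $\mathcal C\mathsf L_1=\frac\epsilon2\big(k'(x)+k'(x-\epsilon)\big)$. The elementary integral $\int\big[\frac14-h(x-u)h(x-v)\big]dx=g(u-v)$ yields
$$\int\log\operatorname{ch}(x-u)\,h'(x-v)\,dx=g(u-v),\qquad \int h(x-u)\,h'(x-v)\,dx=g'(v-u).$$
Substitute $k=-\nu_ch(x-c)$ and $\mathsf L_0=\sum_\alpha\log\operatorname{ch}(x-a_\alpha)$. The three terms of $I$ become $\epsilon$ times the three terms of (10). Thus $I/2\pi\hbar=\frac i{2\pi}(E-1)W^{\rm inst}$.

Integrating (15) from $\kappa=0$ completes the proof. ∎

## 6. Rigidity of solutions of (8)

Let $\operatorname{Re}\hbar>0$ and $0<\operatorname{Im}a<\pi$. Put $\hat\epsilon=4\pi^2i/\hbar$ and $\hat a_n=2\pi(a+\pi in)/\hbar$. Define $b_n$ by
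$$b_0=e^{\Phi(a)},\qquad b_{-1}=e^{\Phi(a-\pi i)},\qquad b_{n+1}b_{n-1}=b_n^2\operatorname{sh}(2\hat a_n)^{-2}.$$
Set
$$\tau_n=b_n\,e^{-(a+\pi in)^2\ell/2\pi\hbar}\,Z(\hat a_n,\theta^4;\hat\epsilon,-\hat\epsilon),\qquad D=\exp\sum_{k\ge1}\frac{(-1)^{k-1}\theta^{2k}}{k\operatorname{sh}(k\hat\epsilon/2)^2}.$$
For $v=(a,\alpha,\beta,\sigma)\in\mathbb C^4$ and $j=0,1$, define
$$K_j(v,\ell)=D^{-1}e^{\alpha+\beta\ell}\sum_{n\equiv j}e^{n\sigma}\tau_n .$$

We use these sums for $a$ near a point $a_0$, for bounded $\operatorname{Im}\ell$, and for $\operatorname{Re}\ell\ll0$, in two cases:

- **(a)** $\hbar\notin\mathbb R$, $a_0$ is sufficiently close to $i\pi/2$, and $2a_0\notin i\hbar\mathbb Z+2\pi i\mathbb Z$.
- **(b)** $\hbar/\pi$ is a positive irrational algebraic number, and $\operatorname{Re}a_0$ is large.

In both cases, uniformly in $n$, the numbers $|\operatorname{sh}2\hat a_n|$ are bounded below, $Z=1+O(\theta^4)$, and $D=1+O(\theta^2)$. In case (a), this holds because $\operatorname{Re}\hat\epsilon\ne0$, so all the factors $|\operatorname{sh}w|$ are bounded below. In case (b), it follows from Lemma 5 and Liouville's inequality. Hence $|b_n|\le e^{C(1+n^2)}$, and the sums converge.

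For constant $v$, the pair $(K_0,K_1)$ solves (8). Indeed, $D(\ell+2\pi i)D(\ell-2\pi i)=(1+\theta^2)D(\ell)^2$. After this factor is removed, the coefficient of $e^{2k\sigma}$ in (8) is (Q3) at $(\hat a_k,\theta^4,\hat\epsilon)$.

The term $n=-j$ strictly dominates $K_j$ as $\operatorname{Re}\ell\to-\infty$. For real $\hbar$ this follows from $0<\operatorname{Im}a<\pi$. At $a=i\pi/2$, the relative size of $\tau_n$ is $\theta^{n^2+n}$. So, for some $c>0$,
$$\log K_j=\Lambda_j(v,\ell)+O(e^{c\operatorname{Re}\ell}),\qquad \Lambda_j=\alpha-j\sigma+\Phi(a-j\pi i)+\Big(\beta-\frac{(a-j\pi i)^2}{2\pi\hbar}\Big)\ell .\tag{16}$$
Let $\Lambda(v)\in\mathbb C^4$ list the coefficients of the affine functions $\Lambda_0,\Lambda_1$ of $\ell$. The map $\Lambda$ is locally biholomorphic, since one can solve successively for $a,\beta,\alpha,\sigma$.

**Lemma 7.** Assume (a) or (b), and let $v_*$ have first coordinate $a_0$. Let $(X_0,X_1)$ be a holomorphic solution of (8) on a half-strip $\operatorname{Re}\ell\ll0$, $|\operatorname{Im}\ell|<2\pi+\delta$, with
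$$\log X_j=\Lambda_j(v_*,\ell)+O(e^{c\operatorname{Re}\ell}).$$

1. There is a holomorphic germ $\tilde v(m)$ with $\tilde v(0)=v_*$ such that $X_j(\ell)=K_j(\tilde v(e^\ell),\ell)$. It depends holomorphically on parameters for which the hypotheses hold locally uniformly.
2. Suppose $v'(m)$ is a germ with $v'(0)=v_*$, and $\log X_j-\log K_j(v'(m),\ell)=O(m^N)$ for real $\ell$ and $j=0,1$. Then $\tilde v\equiv v'\pmod{m^N}$.

*Proof.* For a pair of functions, let $\mathcal I_\ell\in\mathbb C^4$ list the coefficients of the affine functions that interpolate their logarithms at $\ell$ and $\ell+2\pi i$. By (16), $\mathcal I_\ell K(v,\cdot)\to\Lambda(v)$ as $\operatorname{Re}\ell\to-\infty$, uniformly for $v$ near $v_*$. Also $\mathcal I_\ell X\to\Lambda(v_*)$.

By the inverse function theorem, for $-2\pi-\delta<\operatorname{Im}\ell<\delta$ and $\operatorname{Re}\ell\ll0$ there is a unique $v(\ell)$ near $v_*$ with $\mathcal I_\ell K(v(\ell),\cdot)=\mathcal I_\ell X$. It is holomorphic in $\ell$ and in the parameters, and it tends to $v_*$.

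Let $|\operatorname{Im}\ell|<\delta$. The two solutions $X$ and $K(v(\ell-2\pi i),\cdot)$ agree at $\ell-2\pi i$ and at $\ell$. By (8), they agree at $\ell+2\pi i$. Their logarithms agree there too, since the second differences of both logarithms tend to $0$. By uniqueness, $v(\ell)=v(\ell-2\pi i)$.

Thus $v$ is a bounded holomorphic function of $m=e^\ell$ on a punctured disc. This proves part 1.

For part 2, suppose $\tilde v$ and $v'$ first differ at order $m^k$. By (16) and Cauchy's estimates, the difference between the corresponding $\log K_j$ is $m^k(A_j+B_j\ell+o(1))$. The four coefficients $A_j,B_j$ are not all zero, because $d\Lambda$ is invertible. Hence $k\ge N$. ∎

## 7. Proof of Theorem 1, part 2

Let $X_j=\Xi((-1)^j\kappa,\ell)$, with $\kappa=2\cosh a_0$ and $0<\operatorname{Im}a_0<\pi$. Define a formal series $v(m)$ by
$$a=a(\kappa,m),\qquad \alpha+\beta\ell+n\sigma=\frac i{2\pi}\big((E-1)W^{\rm inst}\big)(a+\pi in,\ell)-\mathcal S(0).$$
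This is possible because $W^{\rm inst}$ is $\pi i$-periodic in $a$, so the right side is affine in $n$ and $\ell$. The symmetries noted in §3 give
$$\Lambda_j(v(m),\ell)=\mathcal S((-1)^j\kappa)-\mathcal S(0).\tag{17}$$

We will use the *two-constants theorem*. Suppose $f$ is holomorphic with $|f|\le M_1$ in a disc or rectangle, or more generally a Jordan domain, and $|f|\le M_0\le M_1$ on a segment or closed disc inside it. Then $|f|\le M_0^{\mathsf h}M_1^{1-\mathsf h}$, where $\mathsf h$ is the harmonic measure of that subset. The function $\mathsf h$ is positive, and close to $1$ near the subset.

### Step 1: an exact identity for some nonreal $\hbar$

Fix $N\ge2$ and $\hbar_1\in(0,\hbar_N)$, and consider $\log\Xi-[\mathcal S(\kappa)-\mathcal S(0)]_N$. By (7), it is $O(|\ell|)$ for $(\kappa,\hbar)$ in a complex neighbourhood of $(0,\hbar_1)$ and $|\operatorname{Im}\ell|\le2\pi+\hbar_1/2$. By Proposition 6, it is $O(|\ell|m^N)$ for real $\hbar$ and $\ell$.

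Apply the two-constants theorem in $\hbar$. On a smaller neighbourhood of $(0,\hbar_1)$, the difference is $O(m^{N-1})$ for real $\ell$. Apply it again in $\ell$, on translates of a fixed rectangle. The difference is then $O(e^{c\operatorname{Re}\ell})$ for $|\operatorname{Im}\ell|<2\pi+\hbar_1/4$.

Take the union of sufficiently small such polydiscs for $N=2$ and all $\hbar_1\in(0,\hbar_2)$. Intersect it with $\operatorname{Im}\hbar>0$, and remove the locally finite family of hypersurfaces $2a_0\in i\hbar\mathbb Z+2\pi i\mathbb Z$. The result is a connected open set $\mathcal O$. By Theorem 2 and Lemma 7, we have $X_j=K_j(\tilde v(m),\ell)$ on $\mathcal O$, and the Taylor coefficients of $\tilde v$ are holomorphic on $\mathcal O$.

Now fix any $N$. Near $(0,\hbar_1)$ with $\hbar_1$ small enough, the error in (16) is $O(\theta)=O(m^N)$. By (17),
$$\log X_j-\log K_j([v]_N,\ell)=O(m^{N-1})$$
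there, for real $\ell$. So $\tilde v\equiv v\pmod{m^{N-1}}$ on a nonempty open subset of $\mathcal O$, and hence on all of $\mathcal O$.

Since $N$ is arbitrary, $v(m)$ converges on $\mathcal O$, and
$$X_j=K_j(v(m),\ell)\qquad(\operatorname{Re}\ell\ll0).\tag{18}$$

### Step 2: passage to real $\hbar$

Expand $K_j(v(m),\ell)$ formally as
$$\sum_{n\equiv j}\ \sum_{k,k'\ge0}P_{nkk'}(\ell)\exp\Big[\Big(-\frac{(a_0+\pi in)^2}{2\pi\hbar}-\frac\pi{8\hbar}+k+\frac{\pi k'}\hbar\Big)\ell\Big].\tag{19}$$
The $P_{nkk'}$ are polynomials in $\ell$. Their coefficients are meromorphic on the convex domain
$$\Omega=\{(a_0,\hbar):0<\operatorname{Im}a_0<\pi,\ \operatorname{Re}\hbar>0\}.$$
Poles can occur only where $\hbar/\pi\in\mathbb Q$ or $2a_0\in i\hbar\mathbb Z+2\pi i\mathbb Z$. Let $K_j^{[M]}$ be the part of (19) with $|n|,k,k'\le M$.

Fix a target point of type (b). Take a complex line through it and through a point of $\mathcal O$. In this line, choose a Jordan domain $\Omega'\Subset\Omega$ that contains the target and a closed disc $\Delta\subset\mathcal O$. Let $|\operatorname{Im}\ell|<2\pi+\delta$, with $\delta$ small and fixed.

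On $\Delta$, (18) gives $X_j-K_j^{[M]}=O(e^{c_M\operatorname{Re}\ell})$, with $c_M\to\infty$. Multiply this difference by a polynomial on the line that cancels its finitely many poles in $\overline{\Omega'}$ and is nonzero at the target. By (7), the product is $O(e^{-C\operatorname{Re}\ell})$ on $\Omega'$, with $C$ independent of $M$.

At the target, the two-constants theorem gives
$$X_j-K_j^{[M]}=O\big(e^{(\mathsf h\,c_M-C)\operatorname{Re}\ell}\big),$$
with $\mathsf h>0$ independent of $M$. So (19) is an asymptotic expansion of $X_j$ to all orders at the target, uniformly on the half-strip.

In particular, the hypothesis of Lemma 7 holds at the target, and $\log X_j-\log K_j([v]_N,\ell)=O(m^{N-1})$ for every $N$. By Lemma 7, $v(m)$ converges and (18) holds at every point of type (b).

### Step 3: identification with $\Theta$

Keep $\hbar/\pi$ irrational algebraic. We claim that
$$b_n=\exp\big(P(a+\pi in,0)+\varphi(2a+2\pi in)\big).$$
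For $n=0,-1$ this is (13). By the residue series for $\varphi$, the second difference in $n$ of the exponent is $-2\hat a_n-2\log(1-e^{-2\hat a_n})$. This matches the recursion for $b_n$ and proves the claim.

Consequently $e^{\alpha+\beta\ell+n\sigma}\tau_n=e^{J(a+\pi in,\ell)-\mathcal S(0)}$. The series $\mathcal S(0)$ converges for small $m$, since $v(m)$ and $W^{\rm inst}$ do. By §3, $a(\kappa,m)$ is the mirror map. So (18) says
$$\Theta(\mu,\ell)=\mathcal N(\ell)\,\Xi(e^\mu,\ell),\qquad \mathcal N=De^{\mathcal S(0)},$$
for $\mu$ in an open set and $\operatorname{Re}\ell\ll0$.

The identity $\Theta(\mu,\ell)\Xi(e^{\mu'},\ell)=\Theta(\mu',\ell)\Xi(e^\mu,\ell)$ continues analytically, first in $\ell$ and then in $\mu,\mu'$, to the whole domain of Theorem 1. For fixed $\ell$, neither $\Theta$ nor $\Xi$ vanishes identically. Hence $\mathcal N=\Theta/\Xi$ is independent of $\mu$, holomorphic and nonzero on the strip $|\operatorname{Im}\ell|<2\pi+\hbar$.

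### Step 4: the constant

Let $f=\log\mathcal N+A$ on the strip $|\operatorname{Im}\ell|<2\pi+\delta$. It has three properties.

First, $f\to0$ as $\operatorname{Re}\ell\to-\infty$, because $\mathcal S(0)=\Phi(i\pi/2)+\pi\ell/8\hbar+o(1)$.

Second, its second difference with step $2\pi i$ vanishes. That of $\log\mathcal N$ is $\log(1+\theta^2)$, and that of $A$ is
$$\int_{\mathbb R-i0}\frac{e^{is\ell}\,ds}{2s\sinh\hbar s}=-\log(1+\theta^2).$$

Third, $f$ grows at most polynomially as $\operatorname{Re}\ell\to+\infty$. To see this, apply the substitution $(\mu,a,\ell)\mapsto(\mu-\ell/2,\,a-\ell/2,\,-\ell)$. It preserves $\Xi$, since $V_{-r}=e^rV_r$, and it preserves the relation (3). It exchanges $t_1$ and $t_2$, so it preserves $J-P$ by (Q2) and Lemma 5. It changes $P$ by a polynomial in $\ell$ alone. Thus $\log\mathcal N(-\ell)-\log\mathcal N(\ell)$ is a polynomial. So is $A(-\ell)-A(\ell)$, by the residue at $s=0$.

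It follows that $f(\ell+\pi i)-f(\ell-\pi i)$ is $2\pi i$-periodic and polynomially bounded, hence constant. By the first property it is zero. The same argument applied to $f$ gives $f=0$.

This proves (4) when $\hbar/\pi$ is irrational algebraic. Both sides are continuous in $\hbar$, by §2 and §4. So (4) holds for every $\hbar>0$. ∎

## 8. The ABJ(M) matrix model

The normalized grand partition function $\Xi_{k,M}(z)$ of the $U(N)_k\times U(N+M)_{-k}$ matrix model is the Fredholm determinant of the kernel (5) with $\hbar=\pi k$ and with $V_r$ replaced by
$$V^{(M)}(x)=\frac1{e^{x/2}+(-1)^Me^{-x/2}}\prod_{s=-(M-1)/2}^{(M-1)/2}\tanh\frac{x+2\pi is}{2k};$$
see [GHM2, §2].

**Corollary 8.** Let $k>0$, let $0\le M\le k$ be an integer, and put $\hbar=\pi k$ and $\ell=i\pi(k-2M)$. Then $\Xi_{k,M}(z)=\Xi(e^{\ell/4}z,\ell)$. Hence $\Xi_{k,M}(z)$ is given by (4) for large $|z|$.

*Proof.* Here $r=i\hbar/2-i\pi M$. The first identity in (6) gives $V_r(x)=e^{(x-r)/2}\gamma(x+r)\gamma(x-r)$. Apply the third identity $M$ times to $\gamma(x-r)$, and then apply the second. This gives $V_r=e^{-r/2}V^{(M)}$. Finally, $|\operatorname{Im}\ell|\le\hbar$, so Theorem 1 applies. ∎

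This proves the worldsheet and membrane instanton expansion conjectured in [HMMO] for ABJM theory, and its extension to $M>0$ as stated in [GHM2].
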